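# Kunita's flow theorem for stochastic reaction–diffusion systems, and its failure for Lipschitz coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that systems of stochastic reaction–diffusion equations with nonlinear multiplicative Itô noise generate differentiable, compact random dynamical systems. Apart from growth conditions, the coefficients need only be $C^{1,\alpha}$ for some $\alpha>0$, as in Kunita's finite-dimensional theorem. This holds in every dimension, with boundary conditions, and for noises as rough as space-time white noise in dimension one or any subcritical Riesz noise. Dissipative systems have finite-dimensional random attractors. The regularity threshold is sharp: we construct a scalar stochastic heat equation with a bounded Lipschitz coefficient that has no continuous flow.

## 1. Introduction

Chen, Gao, Garrido-Atienza and Schmalfuß [1] construct random dynamical systems for parabolic equations driven by paths of Hölder exponent greater than $1/2$. They point out that for Brownian noise the problem is "rather unsolved", because the exceptional set of the Itô integral depends on the initial state.

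In finite dimensions, Kolmogorov's criterion removes this dependence. Lipschitz coefficients give a continuous flow, and $C^{1,\alpha}$ coefficients give a $C^{1,\beta}$ flow for every $\beta<\alpha$ [2, 3]. We show that the second statement extends to reaction–diffusion systems and that the first does not.

### Setting

Let $D$ be a flat $d$-dimensional torus, or the closure of a bounded smooth domain in $\mathbb R^d$ with Dirichlet or Neumann conditions. Consider the Itô equation
$$du=(\mathcal Lu+f(u))\,dt+\sigma(u)\,dW,\qquad u_t(x)\in\mathbb R^m.\tag{1}$$
Here $\mathcal L=\operatorname{diag}(\kappa_1\Delta,\dots,\kappa_m\Delta)$ with $\kappa_i>0$, and $f:\mathbb R^m\to\mathbb R^m$ and $\sigma:\mathbb R^m\to\mathbb R^{m\times n}$ act pointwise. Solutions are mild solutions.

Give $\mathbb R^m$ the maximum norm. If all $\kappa_i$ are equal, the Euclidean norm may be used instead. Let $E$ be the space of continuous functions $D\to\mathbb R^m$, vanishing on $\partial D$ in the Dirichlet case, with supremum norm $\|\cdot\|$. Then $P_t=e^{t\mathcal L}$ is a strongly continuous contraction semigroup on $E$.

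The $n$ components of $W$ are independent copies of $\sum_j e_j\beta_j$, where $e_j\in L^2(D)$ and the $\beta_j$ are independent two-sided Brownian motions. We work on their canonical space $\Omega$, with the ergodic Wiener shift $\theta_t$. We assume:

**(N)** There are $\eta\in(0,\frac12]$ and a finite measure $\Gamma$ on $D\times D$ such that, for all bounded Borel $\psi$ and all balls $B$ of radius $r$,
$$\sum_j\Big(\int\psi e_j\Big)^2\le\iint|\psi(y)\psi(z)|\,\Gamma(dy,dz),\qquad \Gamma(B\times B)\le Cr^{2d-2+4\eta}.$$

This covers space-time white noise for $d=1$ (with $\eta=\frac14$) and every bounded covariance kernel (with $\eta=\frac12$). It also covers every covariance kernel bounded in modulus by $C|x-y|^{-a}$ with $a<\min(2,d)$, which for Riesz kernels is the whole range of Dalang's condition [4].

We use either of two growth conditions.

**(G)** $f$ and $\sigma$ are globally Lipschitz.

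**(D)** $\sigma$ is bounded and globally Lipschitz. For some $q\ge1$ and $c>0$,
$$|Df(z)|\le C(1+|z|)^{q-1},\qquad \ell(f(z))\le C-c|z|^q,$$
for every $z$ and every linear functional $\ell$ of norm one with $\ell(z)=|z|$.

Condition (D) includes $f(u)=u-|u|^2u$ with equal diffusivities. With arbitrary diffusivities, it includes $f_i(u)=-u_i^3$ plus a Lipschitz coupling.

### Results

**Theorem 1.** *Assume (N) and either (G) or (D). Suppose that $Df$ and $D\sigma$ exist and are locally $\alpha$-Hölder for some $\alpha\in(0,1]$. Then there is a measurable map $\varphi:[0,\infty)\times\Omega\times E\to E$ such that, for each $\zeta\in E$, the process $\varphi(\cdot,\cdot,\zeta)$ is the solution of (1) started from $\zeta$. For every $\omega$:*

1. *$\varphi(0,\omega)=\mathrm{id}$, and $\varphi(t+s,\omega)=\varphi(t,\theta_s\omega)\circ\varphi(s,\omega)$ for all $s,t\ge0$.*
2. *The map $(t,\zeta)\mapsto\varphi(t,\omega,\zeta)$ is continuous.*
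3. *$\varphi(t,\omega)$ is Fréchet differentiable. For every $\beta<\alpha$, its derivative is bounded and $\beta$-Hölder on bounded sets, locally uniformly in $t$.*
4. *For $t>0$, $\varphi(t,\omega)$ maps bounded sets to relatively compact sets.*

**Theorem 2.** *In Theorem 1, assume (D), and suppose that the Hölder constants of $Df$ and $D\sigma$ on the ball of radius $M$ grow at most polynomially in $M$. Then $\varphi$ has a compact invariant random set $\mathcal A(\omega)$ that pullback attracts all bounded sets. Its upper box-counting dimension in $E$ is almost surely bounded by a finite constant. Moreover,*
$$\sup_{t\le1,\ \zeta\in\mathcal A(\omega)}\log^+\|D\varphi(t,\omega,\zeta)\|$$
*is bounded by a random variable with moments of all orders.*

**Theorem 3.** *Let $\xi$ be space-time white noise on $\mathbb T=\mathbb R/2\pi\mathbb Z$. There are a bounded Lipschitz function $\sigma:\mathbb R\to\mathbb R$, a compact set $\mathcal K\subset C^\infty(\mathbb T)$ of real-analytic functions, and arbitrarily small times $t_*>0$ with the following property. For the equation*
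$$\partial_tu=\partial_x^2u+1+\sigma(u)\xi,\tag{2}$$
*the random field $\mathcal K\ni u_0\mapsto u_{t_*}\in L^1(\mathbb T)$ has no continuous modification.*

Thus (2), although classically well posed, generates no continuous flow on $C(\mathbb T)$ or on any $L^p(\mathbb T)$.

### Previous results

Flows are classical for additive noise and for suitable linear noise [5], although even linear equations in infinite dimensions may have none [6, §9.1.2]. For nonlinear noise, progress has come from pathwise solution theories.

- Rough paths give cocycles and attractors for finite-dimensional or trace-class noise, with several derivatives on the coefficient [7, 8].
- Hairer and Pardoux [9] constructed local pathwise solutions for space-time white noise. Chandra, de Lima Feltes and Weber [10] proved global bounds for mildly singular noise.
- Esquivel and Weber [11] obtained a flow for the scalar Allen–Cahn equation on the circle with space-time white noise. They require $\sigma\in C_b^5$, and $\sigma\in C_b^6$ for differentiability.
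- Esquivel and Schwarzfischer [12], and Sauer and Steele [13], proved global pathwise bounds for scalar periodic equations in the full subcritical regime, using the comparison principle. Invariant manifolds and attractors for singular SPDEs are studied in [14, 15].

In these theories, the number of derivatives required of $\sigma$ diverges as the noise approaches criticality. Theorem 1 needs $1+\alpha$ derivatives for every noise satisfying (N). It applies to systems, which in general have no comparison principle, and it allows boundaries and unbounded $\sigma$. To my knowledge, Theorem 3 is the first example of a stochastic heat equation with Lipschitz coefficients and no continuous flow.

The pathwise theories also treat noise that is not white in time, and [1] allows nonlocal coefficients. We treat neither.

### Method

Itô calculus controls one pair of solutions over a short time $\tau$, with failure probability $\exp(-\tau^{-c})$. If all pairs are controlled at a smaller time scale, then near any given point every solution is close to one of a short list of adapted representatives. A union bound over that list controls all pairs at scale $\tau$.

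This induction combines determining nodes [16] with union bounds over nets, in the spirit of [17, 18]. The dimension estimate is a squeezing argument as in [19]. The counterexample uses the second-moment method for mixtures of Gaussian shifts [20].

Throughout, $\|\cdot\|_p$ denotes the norm of $L^p(\Omega)$.

## 2. An estimate for all solutions at once

We use the classical heat kernel bounds. For $t\le1$, with $\mathsf g_t(x,y)=Ct^{-d/2}e^{-c|x-y|^2/t}$, the kernel of each component of $P_t$ satisfies
$$0\le p_t\le\mathsf g_t,\qquad |p_t(x,y)-p_t(x',y)|\le\Big(1\wedge\frac{|x-x'|}{\sqrt t}\Big)\big(\mathsf g_t(x,y)+\mathsf g_t(x',y)\big).\tag{3}$$

### 2.1 Statement

To treat an equation together with its linearisation, we consider unknowns $U=(U^1,U^2)$ with two blocks. Each block is a finite, possibly empty, tuple of elements of $E$, normed by the maximum. In this section $\alpha\in(0,1]$ is arbitrary. Put $\alpha_1=\alpha$, $\alpha_2=1$, and
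$$[z]=\max_i|z^i|^{\alpha_i},\qquad [U]_\infty=\sup_x[U(x)],\qquad Z_{s,t}U=U_t-P_{t-s}U_s.$$
The gauge $[\cdot]$ is subadditive, and $[P_tU]_\infty\le[U]_\infty$.

Consider the system
$$dU=(\mathcal LU+F(U))\,dt+\Sigma(U)\,dW,$$
where $F^1$ and $\Sigma^1$ depend only on the first block. Assume that on each bounded set there are constants $\Lambda_1,\Lambda_2$ such that
$$\begin{aligned}|F^i(z)-F^i(z')|&\le\Lambda_1[z-z']^{1/\alpha_i},&|F^i(0)|&\le\Lambda_1,\\ |\Sigma^i(z)-\Sigma^i(z')|&\le\Lambda_2[z-z']^{1/\alpha_i},&|\Sigma^i(0)|&\le\Lambda_2.\end{aligned}\tag{4}$$

The first block solves a locally Lipschitz equation. Given the first block, so does the second. The standard theory [4, 21] therefore gives unique maximal solutions from adapted data, continuous until their supremum norm blows up. Changing the coefficients outside a ball does not change a solution before it exits that ball.

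**Proposition 4.** *Fix $\alpha$, the block sizes, $\nu\in(0,\eta]$ and $K\ge2$, and put $\gamma=\alpha\nu/8$. There are constants $C_*$ and $\tau_0>0$, with $C_*\tau_0^\gamma\le\frac14$, for which the following holds.*

*Let $\tau_*\le\tau_0$, and suppose that (4) holds on $\{|z^1|,|z^2|\le3\}$ with*
$$\Lambda_1\tau_*+\Lambda_2\tau_*^\eta\le\tau_*^\nu.\tag{5}$$
*Let $\mathcal U$ be a countable family of maximal solutions, each started at a deterministic time. Then the following event has probability at least $1-\exp(-\tau_*^{-\nu/4})$.*

*Whenever $0\le s<t\le1$, $t-s\le\tau_*$, and $U,V\in\mathcal U$ are defined at time $s$ with $[U_s]_\infty,[V_s]_\infty\le1$, both are defined on $[s,t]$ and*
$$\begin{aligned}[Z_{s,t}U]_\infty&\le C_*(t-s)^\gamma,\\ [Z_{s,t}(U-V)]_\infty&\le C_*(t-s)^\gamma[U_s-V_s]_\infty+C_*(t-s)^K.\end{aligned}\tag{6}$$

The point is that the constants do not depend on $\mathcal U$.

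Until the last paragraph of this section, we compose the coefficients with the radial retraction of each block onto the ball of radius $3$. They are then bounded and satisfy (4) globally, up to a constant factor. Below, $\tau$ is any number in $(0,\tau_*]$, so that (5) also holds for $\tau$. We decrease $\tau_0$ whenever necessary.

### 2.2 One pair of solutions

Define the localised gauge
$$[Y]_{x,\tau}=\sup_y e^{-|x-y|/\sqrt\tau}[Y(y)].$$
It is nondecreasing in $\tau$ and satisfies
$$[Y]_{y,\tau}\le e^{|x-y|/\sqrt\tau}[Y]_{x,\tau}.\tag{7}$$
In particular, if $h\le\tau$ and $[Y'(y)]\le a[Y]_{y,h}+b$ for all $y$, then $[Y']_{x,\tau}\le a[Y]_{x,\tau}+b$ for all $x$.

Gaussian decay absorbs exponential weights. Applying (3) to each block therefore gives
$$[P_tY]_{x,\tau}\le C_0[Y]_{x,\tau}\qquad(t\le\tau),\tag{8}$$
$$[P_hY(y)-P_hY(y')]\le C_0\varepsilon^\alpha[Y]_{y,h}\qquad(|y-y'|\le\varepsilon\sqrt h,\ \varepsilon\le1).\tag{9}$$

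**Lemma 5.** *Let $0\le t-s\le\tau$ and $p\ge2d/\eta$. Let $A$ be a positive $\mathcal F_s$-measurable function on $D$ with $A(y)\le e^{|x-y|/(\alpha\sqrt\tau)}A(x)$. Suppose that predictable fields $G,H$ satisfy*
$$\|G_r(y)/A(y)\|_p\le a_1,\qquad \|H_r(y)/A(y)\|_p\le a_2.$$
*Then $X=\int_s^tP_{t-r}(G_r\,dr+H_r\,dW_r)$ satisfies, on every ball $B$ of radius $\sqrt\tau$,*
$$\big\|\sup_B|X|/A\big\|_p\le C\sqrt p\,(a_1\tau+a_2\tau^\eta),$$
*with $C$ independent of $p$.*

*Proof.* For $r\le\tau$, the function $\mathsf g_r(x,y)e^{|x-y|/(\alpha\sqrt\tau)}$ is bounded by a Gaussian $\tilde{\mathsf g}_r(x,y)$ with different constants. Summing (N) over the balls $B(x,j\sqrt r)$, $j\ge1$, gives
$$\iint\tilde{\mathsf g}_r(x,y)\tilde{\mathsf g}_r(x,z)\,\Gamma(dy,dz)\le Cr^{2\eta-1}.$$

Let $x_0$ be the centre of $B$, and put $b=\sqrt p\,(a_1\tau+a_2\tau^\eta)$. The factor $1/A(x_0)$ can be moved inside the stochastic integral. The Burkholder–Davis–Gundy inequality, whose constant is $O(\sqrt p)$, and Minkowski's inequality then give, for $x,x'\in B$,
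$$\Big\|\frac{X(x)}{A(x_0)}\Big\|_p\le Cb,\qquad \Big\|\frac{X(x)-X(x')}{A(x_0)}\Big\|_p\le Cb\Big(\frac{|x-x'|}{\sqrt\tau}\Big)^\eta.$$
For the second bound we used (3), the inequality $1\wedge a\le a^\eta$, and $\int_0^\tau r^{\eta-1}dr=\tau^\eta/\eta$.

Chaining over nets of mesh $2^{-j}\sqrt\tau$ bounds the $L^p$ norm of the supremum by $Cb\sum_j2^{jd/p-j\eta}\le Cb$. Finally, $A$ is comparable to $A(x_0)$ on $B$. ∎

**Lemma 6.** *Let $U,V$ be solutions on $[s,t]$, where $t-s\le\tau$. With probability at least $1-\exp(-\tau^{-\nu/2})$,*
$$[Z_{s,t}(U-V)(x)]\le\tau^{2\gamma}[U_s-V_s]_{x,\tau}\ \text{ for all }x,\qquad [Z_{s,t}U]_\infty\le\tau^{2\gamma}(1+[U_s]_\infty).$$

*Proof.* Put $Y=U-V$, $p=\tau^{-\nu}$ and $A(x)=[Y_s]_{x,\tau}+\delta$, where $\delta>0$. Let
$$Q=\sup_{r\in[s,t],\,y\in D}\big\|[Y_r(y)]/A(y)\big\|_p.$$
This is finite by (8) and the boundedness of the coefficients.

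Apply Lemma 5 to block $i$, with weight $A^{1/\alpha_i}$, exponent $p\alpha_i$, and $a_j=C\Lambda_jQ^{1/\alpha_i}$. By (5), for $r\in[s,t]$,
$$\big\|\sup_B[Z_{s,r}Y]/A\big\|_p\le C\tau^{\alpha\nu/2}Q=C\tau^{4\gamma}Q.$$
Together with (8), this gives $Q\le C_0+C\tau^{4\gamma}Q$, and hence $Q\le2C_0$.

By Markov's inequality, the supremum over $B$ exceeds $\tau^{2\gamma}$ with probability at most $(C\tau^{2\gamma})^p\le e^{-p}$. Sum over $C\tau^{-d/2}$ balls and let $\delta\downarrow0$.

The second estimate is proved in the same way, with $A=1+[U_s]_\infty$ and with $1+[U_r(y)]$ in place of $[Y_r(y)]$. ∎

### 2.3 Induction on scales

Suppose for now that $\mathcal U$ is finite. For an interval $I=[s,s+\tau]$, call $U\in\mathcal U$ *active* if it has started by time $s$ and $[U_s]_\infty\le1/\tau$. Write $Z_I=Z_{s,s+\tau}$. Call $I$ *good* if, for all active $U,V$ and all $x$,
$$[Z_I(U-V)(x)]\le\tau^\gamma[U_s-V_s]_{x,\tau}+\tau^K,\tag{10}$$
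$$[Z_IU]_\infty\le3\tau^\gamma(1+[U_s]_\infty).\tag{11}$$

**Lemma 7.** *There is an integer $L$, independent of $\mathcal U$, with the following property. For each interval $I$ of length $\tau\le\tau_*$, there is an event $G_I$ of probability at least $1-\exp(-\tau^{-\nu/3})$ on which $I$ is good whenever its $L$ equal subintervals are good.*

*Proof.* Put $k=\lceil32d(K+2)/(\alpha\nu)\rceil$. We will choose $L>k$, and then $\tau_0$. In this proof, constants $C$ do not depend on $L$. Write
$$h=\tau/L,\qquad t_j=s+jh,\qquad [\cdot]_x=[\cdot]_{x,\tau}.$$
In Steps 1, 2 and 4 we assume that the subintervals are good.

*Step 1: stability.* Let $U$ be active on $I$. By induction, (11) gives
$$1+[U_{t_j}]_\infty\le(1+3h^\gamma)^j(1+1/\tau)\le1/h.$$
So $U$ is active on every subinterval.

Let $Y$ be the difference of two members active on $I$, and write $Y_j=Y_{t_j}$. We have
$$Z_{t_i,t_j}Y=\sum_{l=i}^{j-1}P_{t_j-t_{l+1}}Z_{t_l,t_{l+1}}Y.$$
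By (8) and (10), the $l$-th term has gauge $[\cdot]_x$ at most $C_0(h^\gamma[Y_l]_x+h^K)$. Since $C_0Lh^\gamma\le\frac12$, we can absorb $\max_{l\ge i}[Y_l]_x$. This gives, for $i\le j$,
$$[Y_j]_x\le C([Y_i]_x+Lh^K),\qquad [Z_{t_i,t_j}Y]_x\le C(j-i)(h^\gamma[Y_i]_x+h^K).\tag{12}$$

*Step 2: determining nodes.* Put $\varepsilon=\tau^{\nu/(16d)}$. Take a maximal $\varepsilon\sqrt h$-separated subset of $D$, and let $\mathcal G_x$ be its intersection with $B(x,2\sqrt\tau/\varepsilon)$. Then $|\mathcal G_x|\le CL^{d/2}\tau^{-\nu/8}$. We claim that
$$[Y_j(y')]\le h^K\ \text{ for all }y'\in\mathcal G_x,\ 1\le j\le k\quad\Longrightarrow\quad[Y_k]_x\le7h^K.\tag{13}$$

If $|y-x|\le\sqrt\tau/\varepsilon$, choose $y'\in\mathcal G_x$ within $\varepsilon\sqrt h$ of $y$. For $j<k$, write
$$Y_{j+1}(y)=Y_{j+1}(y')+\big(P_hY_j(y)-P_hY_j(y')\big)+Z_{t_j,t_{j+1}}Y(y)-Z_{t_j,t_{j+1}}Y(y').$$
By (9), (10) and $h^\gamma\le\varepsilon^\alpha$,
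$$[Y_{j+1}(y)]\le C\varepsilon^\alpha[Y_j]_y+3h^K.$$
The remaining points $y$ contribute at most $2e^{-1/\varepsilon}/h\le h^K$ to $[Y_{j+1}]_x$. Hence, by (7),
$$[Y_{j+1}]_x\le\varepsilon^{\alpha/2}[Y_j]_x+3h^K.$$
Since $[Y_0]_x\le2/\tau$ and $\varepsilon^{k\alpha/2}\le\tau^{K+2}$, iteration proves (13).

*Step 3: representatives.* Partition $\{[z]\le1/h\}$ into at most $h^{-C}$ Borel cells of gauge diameter at most $h^K$. Add the complement as one more cell. Let $\mathcal X$ be a maximal $\sqrt\tau$-separated subset of $D$.

For $x\in\mathcal X$, the *$x$-label* of $U$ is the list of cells containing the values $U_{t_j}(y')$, for $y'\in\mathcal G_x$ and $1\le j\le k$. The number of pairs consisting of a point $x\in\mathcal X$ and a possible $x$-label is at most
$$C\tau^{-d/2}\exp\big(CkL^{d/2}\tau^{-\nu/8}\log(1/h)\big)\le\exp(\tau^{-\nu/4}).$$

For each such pair, take as representative the first active member with that label. If there is none, take the first member started by time $s$. (If no member has started, there is nothing to prove.)

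These choices are $\mathcal F_{t_k}$-measurable. Each representative is therefore an adapted solution on $I'=[t_k,s+\tau]$.

Let $G_I$ be the event that the conclusions of Lemma 6 hold:

- on $I'$, for all pairs of representatives;
- on $I$, for the first member minimising $[U_s]_\infty$ among those started by time $s$.

The last choice is $\mathcal F_s$-measurable. Consequently,
$$\mathbb P(G_I^c)\le\big(e^{2\tau^{-\nu/4}}+1\big)e^{-\tau^{-\nu/2}}\le e^{-\tau^{-\nu/3}}.$$

*Step 4: closing the induction.* Work on $G_I$. Let $U,V$ be active, put $Y=U-V$, and fix $x\in\mathcal X$. Let $\bar U,\bar V$ be the representatives of their $x$-labels. By (13),
$$[U_{t_k}-\bar U_{t_k}]_x\le7h^K,\qquad [V_{t_k}-\bar V_{t_k}]_x\le7h^K.$$
Decompose
$$Z_IY=P_{s+\tau-t_k}Z_{s,t_k}Y+Z_{I'}(U-\bar U)+Z_{I'}(\bar V-V)+Z_{I'}(\bar U-\bar V).$$
By (8) and (12), the first term has gauge $[\cdot]_x$ at most $Ck(h^\gamma[Y_0]_x+h^K)$, and the next two have gauge at most $CLh^K$. On $G_I$, the last has gauge at most $\tau^{2\gamma}([Y_k]_x+14h^K)$. Using (12) once more, we obtain
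$$[Z_IY]_x\le C(kL^{-\gamma}+\tau^\gamma)\tau^\gamma[Y_0]_x+CL^{1-K}\tau^K.$$

By (7), the same estimate holds for every $x\in D$, with $e^2C$ in place of $C$. Choose $L$ so large that $e^2CkL^{-\gamma}\le\frac12$ and $e^2CL^{1-K}\le1$. For small $\tau_0$, this proves (10).

Finally, apply (10) to $U$ and the minimising member. This gives
$$[Z_IU]_\infty\le\tau^{2\gamma}(1+[U_s]_\infty)+2\tau^\gamma[U_s]_\infty+\tau^K,$$
which implies (11). ∎

### 2.4 Proof of Proposition 4

First let $\mathcal U$ be finite. By Lemma 6, all $L$-adic subintervals of $[0,1]$ of length $L^{-j}$ are good outside an event of probability at most
$$|\mathcal U|^2L^j\exp(-L^{j\nu/2}).$$
This tends to zero as $j\to\infty$. By Lemma 7, all $L$-adic intervals of length at most $\tau_*$ are therefore good outside an event of probability at most
$$\sum_{\tau=L^{-j}\le\tau_*}\tau^{-1}e^{-\tau^{-\nu/3}}\le e^{-\tau_*^{-\nu/4}}.$$
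This bound is independent of $\mathcal U$, so it extends to countable families by monotonicity.

Let $s<t$ be $L$-adic with $t-s\le\tau_*$. Write $[s,t]$ as a union of consecutive $L$-adic intervals $I_j$, with at most $2L$ of each length. Then
$$\sum_j|I_j|^\gamma\le C(t-s)^\gamma,\qquad \sum_j|I_j|^K\le(t-s)^K.$$
If $[U_s]_\infty\le\frac32$, then (11) keeps $[U]_\infty\le2$ at all the endpoints, so $U$ is active on each $I_j$. Summing (10) and (11), and using that $P_t$ is a contraction, proves (6) for data of gauge at most $\frac32$. By continuity, $t$ may be real.

It remains to remove the cutoff. For every original member $U$ and every $L$-adic time $r$, start a solution of the cutoff system at time $r$. Its initial value is $U_r$ if that is defined and $\|U_r\|\le\frac32$, and is $0$ otherwise. Apply what we have proved to this countable family.

By (6), these solutions have norm less than $3$ on $[r,r+\tau_*]\cap[0,1]$. Those started from $U_r$ therefore coincide with $U$ on that interval. For $s$ as in the proposition, let $r\downarrow s$. ∎

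## 3. Proof of Theorem 1

Let $E_0$ be a countable dense $\mathbb Q$-linear subspace of $E$. Let $\mathcal S$ be a countable family of maximal solutions of (1), started at deterministic times. We require it to contain the solution $u^{s,\zeta}$ started from $\zeta$ at time $s$, for every $s\in\mathbb Q$ and $\zeta\in E_0$. By stationarity, Proposition 4 applies on every time interval of length one.

### 3.1 Uniform bounds

**Lemma 8.** *Almost surely no member of $\mathcal S$ blows up, and for all $R,T$,*
$$\sup\{\|u_t\|:u\in\mathcal S,\ -T\le s\le t\le T,\ \|u_s\|\le R\}<\infty.$$
*Under (D), there are a constant $\vartheta\in(0,1)$ and a random variable $M_0$ with all moments such that, for all members defined at the initial times shown,*
$$\|u_t\|\le2(\|u_s\|+M_0)\quad(0\le s\le t\le1),\qquad \|u_1\|\le\vartheta(\|u_0\|+M_0).\tag{14}$$

*Proof.* It suffices to work on $[0,1]$.

*Case (G).* The function $u/M$ solves a one-block system satisfying (4) with exponent $1$ and with constants independent of $M\ge1$. Apply Proposition 4 with $\nu=\eta/2$ and $\tau_*=1/N$, at the levels $M=R,2R,\dots,2^{N-1}R$, where $R\ge1$.

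Outside an event of probability at most $N\exp(-N^{\eta/8})$, a norm bounded by one of these levels $M$ stays below $2M$ for a time $1/N$. Hence $\|u_s\|\le R$ implies $\|u_t\|\le2^NR$ up to time $1$. Let $N\to\infty$.

*Case (D).* For rational $r$, put $z^r_t=\int_r^tP_{t-s}\sigma(u_s)\,dW_s$. Consider the solutions
$$U=(u/M,\ z^r/\sqrt M),$$
started at time $r$. If $u$ is not defined at time $r$, start the system from $0$ instead.

A bounded Lipschitz function is globally $\frac12$-Hölder. So (4) holds with exponent $\frac12$, with $\Lambda_1=CM^{q-1}$ and $\Lambda_2=C$. For large integers $M$, Proposition 4 applies with
$$\tau_*=\tau=1/\lceil M^{q-3/4}\rceil,\qquad \nu=\tfrac12\min\{\eta,(4q-3)^{-1}\}.$$
The failure probabilities are at most $\exp(-M^c)$ for some $c>0$. The conclusion therefore holds for all integers $M\ge M_0$, where $M_0$ is a random integer with all moments. We take $M_0$ larger than a suitable constant.

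Suppose that $M\ge M_0$ and $\|u_r\|\le M$. On $[r,r+\tau]\cap[0,1]$ we then have $\|u\|\le2M$ and $\|z^r\|\le\sqrt M$. The function $y=u-z^r$ is a mild solution of $\partial_ty=\mathcal Ly+f(u)$.

At a time when $\|y_t\|\ge M/4$, choose a point $x$ and a functional $\ell$ of norm one with $\ell(y_t(x))=\|y_t\|$. The point $x$ is not on a Dirichlet boundary. Apply $\ell$ to the mild formula on $[t-h,t]$, evaluated at $x$. This gives
$$\limsup_{h\downarrow0}\frac{\|y_t\|-\|y_{t-h}\|}{h}\le\ell(f(u_t(x)))\le C-c\|y_t\|^q+CM^{q-1/2}\le-2c'M^q.$$
Since $\tau M^q\ge\frac12M^{3/4}$, which dominates $\sqrt M$, it follows that, if $r+\tau\le1$,
$$\|u_{r+\tau}\|\le\max\{\|u_r\|-c'\tau M^q,\ M/2\}.$$

Iteration gives $\|u_t\|\le2M$ on $[r,1]$. For $r=0$, it also gives $\|u_1\|\le\vartheta M$ with $\vartheta=\max\{1-c',\frac12\}$. Take $M=\max\{M_0,\lceil\|u_r\|\rceil\}$. For irrational $s$, let $r\downarrow s$. ∎

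### 3.2 Differences of solutions

Put $\bar f(a,b)=\int_0^1Df(b+r(a-b))\,dr$, and define $\bar\sigma$ likewise. For $u,v\in\mathcal S$, consider the linear equation
$$dw=\big(\mathcal Lw+\bar f(u,v)w\big)\,dt+\big(\bar\sigma(u,v)w\big)\,dW.\tag{15}$$
One solution is $u-v$. Let $\mathcal W(u,v)$ consist of all rational linear combinations of $u-v$ and of the solutions of (15) started from $E_0$ at rational times. Each combination is considered from the latest starting time involved.

The triples $U=((u,v)/M,\,w)$, with $w\in\mathcal W(u,v)$, form a countable family of solutions of a two-block system. This system satisfies (4) on $\{|z^1|,|z^2|\le3\}$ with some constant $\Lambda(M)$. This is where we use the Hölder continuity of $Df$ and $D\sigma$.

Apply Proposition 4 with $\nu=\eta/2$ and $\tau_*=1/N$, where
$$N\ge\max\{1/\tau_0,\ (2\Lambda(M))^{2/\eta}\}.\tag{16}$$
We obtain an event $\Omega(M,N)$ of probability at least $1-\exp(-N^{\eta/8})$. On this event, if $0\le s<t\le1$, $t-s\le1/N$ and $\|u_s\|,\|v_s\|\le M$, then
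$$\|Z_{s,t}u\|\le C_*M(t-s)^\gamma,\qquad \|Z_{s,t}w\|\le C_*(t-s)^\gamma\|w_s\|.\tag{17}$$
The second inequality follows by applying the first line of (6) to rational multiples of $w$. In particular, it has no additive error.

If $(u',v',w')$ is another such triple, with $w_s=w'_s$ of norm at most $1$, the second line of (6) gives
$$\|w_t-w_t'\|\le(\|u_s-u_s'\|+\|v_s-v_s'\|)^\alpha+C_*(t-s)^K.\tag{18}$$

Almost surely, for all integers $M\ge1$ and $K\ge2$ and every window $[j/2,j/2+1]$, $j\in\mathbb Z$, these estimates hold for some $N$. Fix such an $\omega$, for which Lemma 8 also holds. In the next subsection, times lie in $[-T,T]$ and initial values have norm at most $R$. Constants may depend on $\omega,R,T,K$.

### 3.3 The flow

By Lemma 8, we can iterate (17) to obtain
$$\|w_t\|\le C\|w_s\|,\qquad\text{and in particular}\qquad\|u_t-v_t\|\le C\|u_s-v_s\|.$$
For rational $s$, the map $\zeta\mapsto u_t^{s,\zeta}$ therefore extends to a map $\phi_{s,t}:E\to E$ that is Lipschitz on bounded sets. Every member of $\mathcal S$ defined at time $s$ satisfies $u_t=\phi_{s,t}(u_s)$. Hence $\phi_{s,t}=\phi_{r,t}\circ\phi_{s,r}$ for rational $r\in[s,t]$.

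In the same way, $w_t=J_{s,t}(u,v)w_s$ for linear operators $J_{s,t}(u,v)$ of norm at most $C$. They satisfy $J_{s,t}=J_{r,t}J_{s,r}$.

*Differentiability.* Put $\delta=\|u_s-u_s'\|+\|v_s-v_s'\|$. For large $j$, split $[s,t]$ at rational points into $j$ intervals of length at most $C/j$. Telescoping the operator products and using (18) gives
$$\|J_{s,t}(u,v)-J_{s,t}(u',v')\|\le Cj(\delta^\alpha+j^{-K}).$$
For small $\delta$, choose $j\asymp\delta^{-\alpha/K}$. The right side is then at most $C\delta^{\alpha(1-1/K)}$.

Since $K$ is arbitrary, $J_{s,t}(u^{s,\zeta},u^{s,\zeta'})$ extends to a function $J_{s,t}(\zeta,\zeta')$ on $E^2$ that is $\beta$-Hölder on bounded sets for every $\beta<\alpha$. It satisfies
$$\phi_{s,t}(\zeta)-\phi_{s,t}(\zeta')=J_{s,t}(\zeta,\zeta')(\zeta-\zeta').$$
Thus $D\phi_{s,t}(\zeta)=J_{s,t}(\zeta,\zeta)$, with the required bounds.

*Real starting times.* Set $\phi_{s,t}=\mathrm{id}$ for $t\le s$. For nearby rationals $s<s'$, the flow property and (17) give
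$$\sup_t\|\phi_{s,t}(\zeta)-\phi_{s',t}(\zeta)\|\le C\sup_{h\le s'-s}\|P_h\zeta-\zeta\|+C(s'-s)^\gamma.$$
So $\phi$ extends to a flow that is jointly continuous in $(s,t,\zeta)$.

The derivative bounds persist under this extension. Indeed, the uniform Taylor remainder bound $C\|\zeta'\|^{1+\beta}$ shows that $D\phi_{s_j,t}(\zeta)\zeta'$ is a Cauchy sequence whenever $s_j\to s$.

*Compactness.* Let $s<t$. By (17), for every small $h$, the image of a bounded set under $\phi_{s,t}$ lies within $Ch^\gamma$ of the image of a fixed ball under $P_h$. Since $P_h$ is compact, the former image is totally bounded.

*Identification.* Given $s\in\mathbb R$ and $\zeta\in E$, add the corresponding Itô solution $u$ to $\mathcal S$. This does not change $\phi$. Almost surely $u_t=\phi_{r,t}(u_r)$ for all rational $r\in(s,t]$. Letting $r\downarrow s$ gives $u_t=\phi_{s,t}(\zeta)$.

### 3.4 Perfection

We use the usual Fubini argument; compare [3]. Choose a Borel version of $\phi$ that has all the preceding properties on a Borel set $\Omega_1$ of full measure. Put
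$$\phi^r_{s,t}(\omega)=\phi_{s-r,t-r}(\theta_r\omega).$$
By uniqueness and continuity, $\phi^r=\phi$ almost surely for each $r$.

Let $\Omega_0$ be the set of $\omega$ such that, for Lebesgue-almost all $(r,r')$, both $\theta_r\omega$ and $\theta_{r'}\omega$ lie in $\Omega_1$ and $\phi^r(\omega)=\phi^{r'}(\omega)$. Equality of continuous flows can be tested on countably many arguments. By Fubini's theorem, $\Omega_0$ is Borel and has full measure. It is also shift invariant.

On $\Omega_0$, let $\tilde\phi=\int_0^1\phi^r\,dr$ be the almost-everywhere value of $\phi^r$. The identity $\phi^r_{s,t}(\theta_a\omega)=\phi^{r+a}_{s+a,t+a}(\omega)$ gives
$$\tilde\phi_{s,t}(\theta_a\omega)=\tilde\phi_{s+a,t+a}(\omega)\qquad\text{for all }a\in\mathbb R.$$
Set $\varphi(t,\omega)=\tilde\phi_{0,t}(\omega)$ on $\Omega_0$, and $\varphi(t,\omega)=P_t$ elsewhere. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

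By density, (14) holds for all trajectories of the flow. So does (17), with $w$ the difference of two trajectories of norm less than $M$.

The random variable
$$R(\omega)=1+\sum_{j\ge1}\vartheta^jM_0(\theta_{-j}\omega)$$
has all moments. With $j=\lfloor t\rfloor$, (14) gives
$$\|\varphi(t,\theta_{-t}\omega,\zeta)\|\le2\vartheta^j\big(\|\zeta\|+M_0(\theta_{-j-1}\omega)\big)+R(\omega)-1.$$
The closed ball $B_{R(\omega)}$ therefore pullback absorbs every bounded set. So does the compact set $\overline{\varphi(1,\theta_{-1}\omega)B_{R(\theta_{-1}\omega)}}$.

A continuous cocycle on a Polish space with such a compact absorbing set has a random attractor, namely the closure of the union of the omega-limit sets of bounded sets [22]. Hence $\mathcal A(\omega)$ exists and lies in $B_{R(\omega)}$.

By assumption, $\Lambda(M)$ grows at most polynomially. For some $c>0$, condition (16) thus holds with $M=N^c$ for all large $N$. Let $N(\omega)$ be the least such $N$ for which
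$$\omega\in\Omega(N^c,N)\qquad\text{and}\qquad N^c>2(R+M_0).$$
This random variable has all moments.

During $[0,1]$, the difference $w$ of two trajectories starting in a neighbourhood of $B_R$ satisfies
$$\|w_t-P_{t-s}w_s\|\le\tfrac14\|w_s\|\qquad(0\le t-s\le1/N).\tag{19}$$
Thus $\|D\varphi(t,\omega,\zeta)\|\le(5/4)^N$ for $t\le1$ and $\zeta\in B_R$. This proves the moment assertion.

By (3), the image of the unit ball under $P_{1/N}$ consists of functions bounded by $1$ with Lipschitz constant $C\sqrt N$. Rounding their values on a grid covers this image by $\exp(CN^{d/2})$ sets of diameter at most $\frac14$.

By (19), one step of length $1/N$ therefore maps a set of these trajectories of diameter at most $\delta$ into $\exp(CN^{d/2})$ sets of diameter at most $\delta/2$. Iterating and using invariance, we cover $\mathcal A(\omega)$ by
$$\exp\Big(C\sum_{i=1}^jN(\theta_{-i}\omega)^{1+d/2}\Big)$$
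sets of diameter at most $2^{1-j}R(\theta_{-j}\omega)$.

Almost surely $\log R(\theta_{-j}\omega)=o(j)$. By the ergodic theorem, the upper box-counting dimension is at most $C\,\mathbb E[N^{1+d/2}]/\log2$. ∎

## 5. Proof of Theorem 3

For each initial datum in a large family, we construct a shift of the noise that drives two nearby solutions apart. The family is so large that the mixture of the shifted laws has a density bounded in $L^2$. The unshifted noise must then separate some nearby pair with probability bounded away from zero.

### 5.1 Construction

Put $t_k=k^{-1/3}$ and $\epsilon_k=2^{-k}$. Let $T_k$ be the middle third of $[t_{k+1},t_k]$, and set
$$I_k=[-k^{-2/3},k^{-2/3}],\qquad Q_k=T_k\times I_k.$$
Then $|T_k|\asymp k^{-4/3}$ and $ck^{-2}\le|Q_k|\le k^{-2}$.

We will choose constants $A$, $\Pi\ge10$, $\lambda$ and $k_0$, in this order. Afterwards, an integer $k_1\ge k_0$ will tend to infinity.

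**The coefficient.** On $[-2,\Pi-2]$, define
$$\psi(z)=(1-|z|)_+,\qquad S(z)=\min\{(z-2)_+,\ 1,\ \Pi-2-z\}.$$
Extend both functions so that they change sign under translation by $\Pi$. They are Lipschitz, and for every $z$,
$$\psi(z)S(z+y)=\begin{cases}0,&|y|\le1,\\ |\psi(z)|,&4\le y\le\Pi-4.\end{cases}\tag{20}$$

Let $\chi_k$ be the trapezoidal function supported on $[t_{k+1},t_k]$ and equal to $1$ on the middle half of that interval. Define
$$\sigma(u)=\lambda\sum_{k\ge1}\epsilon_k\chi_k(u)S(u/\epsilon_k).$$
Since $\epsilon_k\|\chi_k'\|_\infty\le C2^{-k}k^{4/3}$, the function $\sigma$ is bounded and Lipschitz. Moreover,
$$|\sigma(u)|\le\lambda\epsilon_k\qquad\text{for }u\le t_k.\tag{21}$$

**The data.** Let $\mu$ be the product of the uniform probability measures on $[0,2^{-n}]$, $n\ge1$. For $a$ in this product space, put
$$v_0^a(x)=-(1-\cos x)^7\Big(1+\sum_{n\ge1}a_n\cos15nx\Big),\qquad v_t^a=P_tv_0^a\le0.$$
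Let $\mathcal K$ consist of all functions $v_0^a+\delta$ with $\delta\in[0,1]$. Their Fourier coefficients decay exponentially, uniformly in $a$. Hence they are real-analytic, and $\mathcal K$ is compact in $C^\infty(\mathbb T)$.

Since $v_0^a$ vanishes to order $14$ at the origin, we have $|v^a|\le Ct^7$ and $|\partial_tv^a|\le Ct^6$ for $|x|\le\sqrt t$. In particular,
$$|v^a|\le Ck^{-7/3},\qquad|\partial_tv^a|\le Ck^{-2}\qquad\text{on }Q_k.\tag{22}$$

**The shifts.** Define the deterministic functions
$$\Theta_k^a(t,x)=\frac{t+v_t^a(x)}{\epsilon_k},\qquad h^a=\frac{A\Pi}{\lambda}\sum_{k=k_0}^{k_1}k^{4/3}\mathbf 1_{Q_k}\psi(\Theta_k^a).$$
Let $\mathbb P^a$ have density $\mathcal E^a=\exp(\xi(h^a)-\frac12\|h^a\|_{L^2}^2)$ with respect to $\mathbb P$. Under $\mathbb P^a$, the field $\xi-h^a$ is a white noise.

### 5.2 The shift separates two solutions

Let $y_k$ solve
$$(\partial_t-\partial_x^2)y_k=A\Pi k^{4/3}\epsilon_k\mathbf 1_{Q_k}|\psi(\Theta_k^a)|,\qquad y_k(0)=0.$$
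We claim that there are absolute constants $c_1,C_1>0$ such that, for $k$ large depending on $\Pi$,
$$0\le y_k\le C_1A\epsilon_k\ \text{ on }[0,1]\times\mathbb T,\qquad y_{k+1}\ge c_1A\epsilon_k\ \text{ on }Q_k.\tag{23}$$

To see this, fix $x\in I_k$. By (22), the time integral of $|\psi(\Theta_k^a)|$ over any subinterval of $T_k$ of length $\Pi\epsilon_k$ lies in $[\epsilon_k/2,2\epsilon_k]$. Consequently,
$$\int_{T_k\cap[0,t]}\frac{|\psi(\Theta_k^a(r,x))|}{\sqrt{t-r}}\,dr\le\frac C\Pi|T_k|^{1/2}+C(\Pi\epsilon_k)^{1/2}\le\frac C\Pi k^{-2/3}.$$
The upper bound follows from $p_t\le Ct^{-1/2}$ and integration over $I_k$.

For the lower bound, the same averaging gives $\int_{Q_{k+1}}|\psi(\Theta_{k+1}^a)|\ge c\Pi^{-1}k^{-2}$. The heat kernel from any point of $Q_{k+1}$ to any point of $Q_k$ is at least $ck^{2/3}$. This proves (23).

Now fix $A=5/c_1$ and $\Pi=10+2C_1A$. Put
$$\delta=5\epsilon_{k_1},\qquad y=\delta+\sum_{k=k_0}^{k_1}y_k.$$
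Since $y_j$ vanishes up to time $t_{j+1}$, (23) gives, for $k_0\le k\le k_1$,
$$y\ge5\epsilon_k\ \text{ on }Q_k,\qquad y\le(\Pi-5)\epsilon_k\ \text{ on }[0,t_k]\times\mathbb T.\tag{24}$$

**Lemma 9.** *Let $k_0$ be large, depending on $\lambda$, and fix $t_*\in T_{k_0}$. Let $u^0$ and $u^1$ solve (2) from $v_0^a$ and $v_0^a+\delta$. Then, for all $a$ and all $k_1\ge k_0$,*
$$\mathbb P^a\big(u^1_{t_*}-u^0_{t_*}\ge3\epsilon_{k_0}\text{ on }I_{k_0}\big)\ge\tfrac12.$$

*Proof.* For $i=0,1$,
$$u_t^i=t+v_t^a+i\delta+\int_0^tP_{t-r}\big(\sigma(u_r^i)h_r^a\big)\,dr+X_t^i,\tag{25}$$
where $X^i$ is the stochastic convolution of $\sigma(u^i)$ against $\xi-h^a$. Define
$$\rho=t_{k_0}\wedge\inf\Big\{t:\max_i\|X_t^i\|\ge2^{-\min(t^{-3},k_1)}\Big\},\qquad \hat u^i=t+v^a+iy+X^i.$$

On $Q_k\cap\{t\le\rho\}$ we have $|X^i|\le\epsilon_k$. By (22) and (24), we also have $\chi_k(\hat u^i)=1$ there. Hence (20) and (24) give
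$$\sigma(\hat u^i)h^a=iA\Pi k^{4/3}\epsilon_k|\psi(\Theta_k^a)|.$$
Thus $\hat u^i$ solves (25) up to time $\rho$, with $X^i$ regarded as a given function. By Gronwall's lemma, $u^i=\hat u^i$ on $[0,\rho]$.

For $k_0\le k\le k_1$ and $t\le t_k\wedge\rho$, it follows that $u^i\le t_k+\Pi\epsilon_k\le t_{k-1}$. By (21), $|\sigma(u^i)|\le2\lambda\epsilon_k$ at these times.

Let $\tilde X^i$ be the convolution with its integrand set to zero after $\rho$. It agrees with $X^i$ up to time $\rho$. A white-noise convolution whose integrand is bounded by $1$ has $L^p$ increments bounded by $C_p(|t-s|^{1/4}+|x-x'|^{1/2})$ [21]. Kolmogorov's criterion therefore gives
$$\Big\|\sup_{t\le t_k}\|\tilde X_t^i\|\Big\|_{L^{48}(\mathbb P^a)}\le C\lambda\epsilon_kt_k^{1/8}.$$

If $\rho<t_{k_0}$, one of these suprema is at least $\epsilon_k/2$. By Markov's inequality,
$$\mathbb P^a(\rho<t_{k_0})\le C\lambda^{48}\sum_{k\ge k_0}k^{-2}\le\tfrac12.$$
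On the complementary event, $u^1-u^0=y+X^1-X^0\ge3\epsilon_{k_0}$ on $Q_{k_0}$. ∎

### 5.3 The second moment of the mixture

**Lemma 10.** *If $\lambda$ and $k_0$ are large, then*
$$\sup_{k_1}\iint e^{\langle h^a,h^b\rangle}\,\mu(da)\,\mu(db)<\infty.$$

*Proof.* Call $k$ *separating* for $(a,b)$ if $|a_n-b_n|\ge e^{-k/100}$ for some $n\le k^{2/3}/100$. For large $k$, and an absolute constant $c_2>0$,
$$(\mu\otimes\mu)(k\text{ is not separating})\le\prod_{n\le k^{2/3}/100}2^{n+1}e^{-k/100}\le e^{-c_2k^{5/3}}.\tag{26}$$

Put $O_k=\int_{Q_k}\psi(\Theta_k^a)\psi(\Theta_k^b)$. Always $|O_k|\le k^{-2}$. We show that
$$|O_k|\le Ck^{-4}\qquad\text{if }k\text{ is separating}.\tag{27}$$
Constants may now depend on $\Pi$.

*Averaging in time.* Put $g=v^b-v^a$ and
$$\Psi(y)=\frac1\Pi\int_0^\Pi\psi(z)\psi(z+y)\,dz.$$
The function $\Psi$ is Lipschitz and changes sign under translation by $\Pi$. It therefore has a bounded primitive.

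By (22), $v^a/\epsilon_k$ and $v^b/\epsilon_k$ vary by $O(k^{-2})$ over time intervals of length $\Pi\epsilon_k$ in $Q_k$. Averaging over such intervals gives
$$O_k=\int_{Q_k}\Psi(g/\epsilon_k)+O(k^{-4}).\tag{28}$$

*Oscillation in space.* Fix $t\in T_k$. Let $G$ be the Fourier truncation of $g_t$ at degree $N=\lceil2k^{2/3}\rceil$. Then $\|g_t-G\|\le Ce^{-2k}$ and $\|G''\|\le C$.

The trigonometric polynomial $(1-\cos x)^7$ has degree $7$ and mean at least $1$. The coefficient of $\cos15nx$ in $g_t$ therefore has modulus at least $|a_n-b_n|e^{-225n^2t}$. Since $k$ is separating, $G'$ has a Fourier coefficient of modulus at least $e^{-k/30}$.

Write
$$e^{iNx}G'(x)=b_0\prod_j(e^{ix}-z_j),$$
with at most $2N$ factors. Every coefficient of this polynomial is bounded by $4^N|b_0|\prod_j\max(1,|z_j|)$. Also,
$$|e^{ix}-z_j|\ge k^{-4}\quad\Longrightarrow\quad|e^{ix}-z_j|\ge\tfrac12k^{-4}\max(1,|z_j|).$$
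Hence, outside at most $2N$ arcs of total length at most $Ck^{-10/3}$,
$$|G'|\ge(4k^4)^{-2N}e^{-k/30}\ge e^{-k/20}.$$

The rest of $I_k$ consists of at most $2N+1$ intervals. On each of them, integration by parts with the primitive of $\Psi$ bounds $|\int\Psi(G/\epsilon_k)\,dx|$ by $C\epsilon_ke^{k/10}$. Replacing $G$ by $g_t$ costs at most $C2^ke^{-2k}$. Therefore
$$\Big|\int_{I_k}\Psi(g_t/\epsilon_k)\,dx\Big|\le Ck^{-10/3}.$$
Integrating over $T_k$ and using (28) proves (27).

*Summation.* Let $k^*$ be the largest non-separating $k\ge k_0$, or $0$ if there is none. By (26), it is finite for almost every $(a,b)$. By (27),
$$\langle h^a,h^b\rangle=\Big(\frac{A\Pi}\lambda\Big)^2\sum_{k=k_0}^{k_1}k^{8/3}O_k\le\Big(\frac{A\Pi}\lambda\Big)^2\big(C+(k^*)^{5/3}\big).$$
Choose $\lambda$ so that $(A\Pi/\lambda)^2\le c_2/2$. The lemma now follows from (26). ∎

### 5.4 Conclusion

Suppose that $\Phi:\mathcal K\to L^1(\mathbb T)$ is a continuous modification of $u_0\mapsto u_{t_*}$. With $\delta=5\epsilon_{k_1}$, define the event
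$$H_{k_1}=\Big\{\max_a\|\Phi(v_0^a+\delta)-\Phi(v_0^a)\|_{L^1}\ge3\epsilon_{k_0}|I_{k_0}|\Big\}.$$
Since $\mathcal K$ is compact, $\Phi$ is almost surely uniformly continuous. Thus $\mathbb P(H_{k_1})\to0$ as $k_1\to\infty$.

Each $\mathbb P^a$ is equivalent to $\mathbb P$, so Lemma 9 gives $\mathbb P^a(H_{k_1})\ge\frac12$ for every $a$. Since $\mathbb E[\mathcal E^a\mathcal E^b]=e^{\langle h^a,h^b\rangle}$, the Cauchy–Schwarz inequality yields
$$\frac12\le\mathbb E\Big[\mathbf 1_{H_{k_1}}\int\mathcal E^a\,\mu(da)\Big]\le\mathbb P(H_{k_1})^{1/2}\Big(\iint e^{\langle h^a,h^b\rangle}\,\mu(da)\,\mu(db)\Big)^{1/2}.$$
By Lemma 10 the right side tends to zero, a contradiction.

Neither $\sigma$ nor $\mathcal K$ depends on $k_0$, so $t_*$ can be taken arbitrarily small. ∎
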